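\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\medskip\noindent{\sc #1. }}{\hfill$\Box$\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{{\sf E}}
\newcommand{\A}{{\cal A}}
\newcommand{\hA}{\widehat{\cal A}}
\newcommand{\hP}{\widehat P}
\newcommand{\cf}{\check f}
\newcommand{\cF}{\check F}
\newcommand{\one}{{\bf 1}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\osc}{{\rm osc}}
\newcommand{\diam}{{\rm diam}\,}

\begin{document}

\title{Spectral Theory and Nonequilibrium Stability\\
for Strongly Mixing Glauber Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\textbf{Short Title:} Stability of Strongly Mixing Dynamics}

\begin{abstract}
\noindent
Let the generator of the Glauber dynamics of a finite-range spin system on $\Z^d$ be perturbed by a small local operator at every site. Our only mixing hypothesis is uniform decay of entropy for the unperturbed system, which holds throughout the strong spatial mixing regime. Neither monotonicity nor weak coupling is needed. We prove:
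\begin{description}
\item \textit{Stability}: Every small change of the jump rates, reversible or not, gives a process with a unique invariant measure, approached exponentially fast from every configuration.
\item \textit{A multiplicative mean ergodic theorem}: For complex perturbations in a ball whose radius does not depend on the volume, the generator has a spectral gap, and its principal eigenfunction is the exponential of a quasilocal Hamiltonian.
\item \textit{Gibbs property}: The nonequilibrium invariant measure is Gibbs for an exponentially decaying potential, and it depends analytically on the perturbation.
\item \textit{Large deviations}: The limiting log-moment generating function of space-time averages is analytic near the origin.
\end{description}
The results apply, for example, to the planar Potts model at every temperature above the critical one.
\end{abstract}

\section{Introduction}

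Consider a system of spins $\{\Phi(t):t\ge0\}$ on $\Z^d$ with generator
\begin{equation}\label{e:A}
\A=\sum_v(G_v-I),
\end{equation}
where the Markov kernel $G_v$ updates the spin at $v$ in detailed balance with a finite-range interaction. This paper is about the perturbed operator
\begin{equation}\label{e:hA}
\hA=\A+\sum_vW_v ,
\end{equation}
where each $W_v$ is small and acts near $v$. If the $W_v$ change the jump rates, then $\hA$ describes a system driven out of equilibrium. If they are multiplication operators, then $\hA$ governs the moment generating functions of space-time averages.

\subsection{Stability of the High-Temperature Phase}

Under strong spatial mixing, the dynamics (\ref{e:A}) relaxes exponentially fast to its unique Gibbs measure \cite{SZ,MO}. Three basic questions arise when the system is weakly driven. Is it still exponentially ergodic? Is its steady state still a Gibbs measure? Does the response series, which expands the steady state in powers of the driving, converge?

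The perturbation in (\ref{e:hA}) has infinite norm, however small its terms are. Moreover, the proofs of ergodicity in \cite{SZ,MO} use functional inequalities for the invariant measure, and for the driven system this measure is unknown. Crawford and De Roeck \cite{CD} answered the first question for {\em attractive} systems, such as the Ising ferromagnet. To the best of our knowledge, it has remained open for general strongly mixing Glauber dynamics, and the other two questions have been answered in this setting only for weak coupling. The three-state Potts model on $\Z^2$ just above its critical temperature is a concrete test case.

We answer all three questions affirmatively in the whole strong mixing regime; see Theorems~\ref{t:stab}, \ref{t:gibbs} and~\ref{t:analytic}.

\subsection{Multiplicative Ergodic Theory}

Our approach comes from Kontoyiannis and Meyn \cite{KM}. They show that a geometric drift condition produces a spectral gap in a weighted supremum norm, and that the gap survives when the kernel is multiplied by $e^{\alpha F}$, for bounded $F$ and small complex $\alpha$. The principal eigenfunction $\cf$ solves the {\em multiplicative Poisson equation}, which in continuous time reads
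\begin{equation}\label{e:mpe}
\hA\cf=\Lambda\cf .
\end{equation}
It is constructed by subtracting a rank-one kernel and summing over the excursions between regenerations. The outcome is the {\em multiplicative mean ergodic theorem} $e^{-t\Lambda}e^{t\hA}\one\to\cf$.

For a system in a volume $V$, the bounds of \cite{KM} allow only perturbations of size $O(1/|V|)$ per site. In Theorem~\ref{t:mmet} we remove this restriction. The rank-one kernel is replaced by a product of operators that reset blocks of spins. The drift condition is replaced by a bound on the set of blocks that a function depends on, and excursions become connected sets in space-time. We obtain
\[
e^{t\hA}\one=\exp\big\{t\Lambda+\cF+O(|V|e^{-b_0t})\big\},
\]
where $\cF=\log\cf$ is a sum of small quasilocal terms. The density of the driven steady state with respect to the equilibrium measure solves (\ref{e:mpe}) for the adjoint of $\hA$, and this yields the Gibbs property.

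The new step is the proof of the drift condition. The updates in a large box can be reordered so that those unaffected by the exterior come first. These form a Glauber dynamics in a shrinking volume. Conditional relative entropy decays under this dynamics, and it can only decrease when the volume shrinks. Consequently, a change of the initial spins at the center of the box is forgotten in total variation by the {\em entire} configuration, and this happens independently in distant boxes (Proposition~\ref{t:forget}).

\subsection{Related Approaches}

\paragraph{A. Coupling criteria.}
The classical $M<\epsilon$ condition \cite{Lig} and the finite-size conditions of Maes and Shlosman \cite{MS} are stable under small changes of the rates. The difficulty is to verify them beyond weak coupling. Strong mixing gives contracting couplings for {\em block} dynamics \cite{AH,DSVW}, but the passage to single-site dynamics by coupling in \cite{DSVW} needs monotonicity. Theorem~\ref{t:stab}~(i) provides the single-site contraction, and appears to be new even when $W=0$.

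\paragraph{B. Monotonicity.}
The closest earlier result is that of \cite{CD}: a finite-range attractive spin system that relaxes exponentially fast still does so after a small perturbation. It covers attractive systems for which strong mixing is not known, so it is not contained in ours. We do not settle whether {\em every} exponentially ergodic particle system is stable.

\paragraph{C. Stability of expectations.}
Cubitt, Lucia, Michalakis and P\'erez-Garc\'{\i}a \cite{CLMP} prove that, under rapid mixing, local expectations change little when the generator is perturbed. This shows that all invariant measures of the perturbed process are locally close to one another, but not that they coincide.

\paragraph{D. Expansions.}
For weakly coupled dynamics, Gibbs properties and analyticity follow from space-time expansions \cite{LMS,BK,MN}; see also \cite{DS}. We borrow the use of long time steps and inclusion--exclusion from this literature and from Yarotsky \cite{Yar}. Reordering local operators into pyramids is familiar from the detectability lemma \cite{AALV}. For static partition functions, Shao and Shi \cite{SS} recently derived zero-freeness from a coupling condition. Our zero-free region concerns the law of the trajectories.

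\paragraph{Organization.}
Section~\ref{s:erg} contains the assumptions and the graphical construction. Stability is proved in Section~\ref{s:stab}, and the spectral theory is developed in Section~\ref{s:spec}. Section~\ref{s:cons} treats the steady state and large deviations, and Section~\ref{s:ex} gives examples. Two standard lemmas are proved in the Appendix.

\section{Ergodicity}\label{s:erg}

\subsection{Dynamics and Perturbations}

Spins take values in a finite set $\Sigma$. Distances in $\Z^d$ are measured in the maximum norm $|\cdot|$. For functions, $\|f\|$ is the supremum norm, and for kernels, $\|M\|=\sup_x\sum_y|M(x,y)|$.

Fix a range $r\ge1$ and a real potential $(J_A)$, where $J_A$ depends on the spins in $A$, $\sup_A\|J_A\|<\infty$, and $J_A=0$ if $\diam A>r$. For finite $U$, let $\mu_U(x,\cdot)$ be the probability measure on the configurations equal to $x$ off $U$ that is proportional to $\exp(-\sum_{A\cap U\ne\emptyset}J_A)$.

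A complex kernel is {\em local at $v$} if it reads and changes only spins within distance $r$ of $v$. Each $G_v$ is a Markov kernel that is local at $v$, changes only the spin at $v$, and is reversible for every $\mu_{\{v\}}(x,\cdot)$. We assume that it gives probability at least $c_0>0$ to each change of that spin. The heat-bath and Metropolis updates are examples. Write $\A_U=\sum_{v\in U}(G_v-I)$.

A {\em perturbation} is a family $W=(W_v)$ of complex kernels, with $W_v$ local at $v$. Put $\|W\|=\sup_v\|W_v\|$. We call $W$ {\em conservative} if $W_v\one=0$ for all $v$. We call it {\em Markovian} if it is real and conservative, and each $G_v+W_v$ has nonnegative off-diagonal entries. Thus existing rates may be raised or lowered, and new jumps of several spins may be added.

In a finite volume $V$, the spins outside $V$ are frozen at an arbitrary boundary condition. A perturbation is then any family $(W_v)_{v\in V}$ of local kernels on $\Sigma^V$, and we write
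\[
\hA=\A_V+\sum_{v\in V}W_v,\qquad \hP^t=e^{t\hA}.
\]
A perturbation on $\Z^d$ is restricted to $V$ by discarding $W_v$ whenever the ball of radius $r$ about $v$ is not contained in $V$. If it is Markovian, it defines a Feller process on $\Sigma^{\Z^d}$. For each $t$ and each local function $f$, the finite-volume functions $\hP^tf$ converge uniformly to the infinite-volume one as $V\uparrow\Z^d$ \cite[Chapter~I]{Lig}.

\subsection{The Ergodicity Condition}

Given an integer $\ell_0$, call the cubes $\ell_0j+\{0,\dots,\ell_0-1\}^d$, $j\in\Z^d$, {\em elementary}, and call their finite unions {\em regular}. Let $H(\cdot|\cdot)$ denote relative entropy. The following condition is assumed throughout.

\begin{quote}
{\bf (UE) Uniform entropy decay.} There are $\ell_0$ and $\kappa>0$ such that, for all regular $U$, all $x$, and all probability measures $\rho$ on the configurations equal to $x$ off $U$,
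\[
H\big(\rho e^{t\A_U}\,\big|\,\mu_U(x,\cdot)\big)\le e^{-\kappa t}H\big(\rho\,\big|\,\mu_U(x,\cdot)\big),\qquad t\ge0 .
\]
\end{quote}

Recall that {\em strong mixing for cubes} means the following: there are $C,\gamma>0$ such that, for every cube $U$, every $A\subset U$, and all $x,x'$ differing only at one site $w\notin U$, the marginals of $\mu_U(x,\cdot)$ and $\mu_U(x',\cdot)$ on $A$ are within $Ce^{-\gamma\,{\rm dist}(w,A)}$ in total variation. For translation-invariant potentials this implies, for a suitable $\ell_0$, a logarithmic Sobolev inequality that is uniform over regular volumes and boundary conditions \cite{MO,Mar}. That inequality implies (UE). Our proofs use only (UE).

All constants below depend only on $d,r,|\Sigma|,\sup_A\|J_A\|,c_0,\ell_0,\kappa$. Finite volumes are always regular.

\subsection{Clocks and Blocks}\label{s:clocks}

Suppose that $\|W\|\le\eta\le1$, and write $W_v=\eta(M_v-I)$. Then $\|M_v\|\le m$ with $m=2$. If all the $M_v$ are Markov kernels, we take $m=1$ instead.

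Give each site a {\em $G$-clock} and an {\em $M$-clock}. These are independent Poisson processes of rates $1$ and $\eta$. Then $\hP^t$ is the expected product of the kernels $G_v$ and $M_v$ attached to the rings in $[0,t]$, with earlier rings on the left.

There is also a pathwise version. Write $M_v(x,y)$ as a local Markov kernel times a local weight of modulus at most $m$. Attach to each ring an independent uniform variable, which is used to sample the update from the spins it reads. Then $\hP^tf(x)$ is the expectation of $f$ at the final configuration times the product of the weights.

Put $r_1=2r+\ell_0$. A {\em chain} is a sequence of rings at increasing times in which consecutive sites are at distance at most $r_1$.

\begin{lemma}\label{t:chain}
{\em (Finite Speed)} There is $c_1\ge r_1$ such that, if $D\ge c_1t$, the probability that some chain in $[0,t]$ starts at a given site and ends at distance at least $D$ from it is at most $e^{-D/r_1}$.
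\end{lemma}

Let $T\ge1$ be a large parameter, and let $\tau\in[T,2T]$. Let $\ell$ be the least multiple of $\ell_0$ with $\ell\ge8c_1T$. For $i\in\Z^d$ set
\[
K_i=\ell i+\{0,\dots,\ell-1\}^d,\quad
Q_i=\{v:{\rm dist}(v,K_i)\le\ell\},\quad
Q_i'=\{v:{\rm dist}(v,K_i)\le\ell/2\}.
\]
The {\em blocks} are the sets $V_i=K_i\cap V$, indexed by ${\cal I}=\{i:V_i\ne\emptyset\}$. For $X\subset{\cal I}$, let $V_X=\bigcup_{i\in X}V_i$, and let $X^{+k}$ be the set of indices in ${\cal I}$ within distance $k$ of $X$. The mean number of $M$-rings in a block during $[0,\tau]$ is at most
\[
a:=2\eta T\ell^d .
\]
For $Z,Y\subset{\cal I}$ define
\[
\hP_{Z,Y}=\exp\Big\{\tau\Big(\A_{V_Z}+\sum_{v\in V_Y}W_v\Big)\Big\}.
\]
This operator uses only the $G$-clocks in $V_Z$ and the $M$-clocks in $V_Y$.

Fix a reference spin. Let $R_i$ be the kernel that resets all spins in $V_i$ to this value, and put
\[
D_i=I-R_i,\qquad D_X=\prod_{i\in X}D_i,\qquad \Pi_X=D_X\prod_{i\in{\cal I}\setminus X}R_i .
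\]
These operators commute, $\|D_i\|\le2$, and $\sum_X\Pi_X=I$. The function $\Pi_Xf$ depends only on the spins in $V_X$.

Call $i$ {\em fast} if some chain of $G$-rings in $Q_i\times[0,\tau]$ has end sites at distance at least $\ell/4$. By Lemma~\ref{t:chain} this has probability at most
\[
p:=(3\ell)^de^{-\ell/(4r_1)} .
\]
We will use the following observation twice.

\begin{quote}
{\bf (C)} Run two copies of the process with the same randomness. Suppose they differ only in their initial spins in $V_i$, or in which $G$-rings in $V_i$ they use. Suppose also that no $M$-ring reads a spin in $Q_i$. If $i$ is not fast, then the copies agree off $Q_i'$ throughout $[0,\tau]$.
\end{quote}
Indeed, the first disagreement off $Q'_i$ would be produced by a chain of $G$-rings in $Q_i$ that starts within distance $r$ of $K_i$ and ends outside $Q_i'$.

\section{Loss of Memory and Stability}\label{s:stab}

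Let $\osc_v(f)$ be the largest change in $f$ caused by changing the spin at $v$, and let $\Lip(f)=\sup_v\osc_v(f)$.

\begin{theorem}\label{t:stab}
{\em (Stability)} There are $\eta_0,b_0>0$ and $B_0<\infty$ such that, for every Markovian perturbation with $\|W\|\le\eta_0$, the following hold on $\Z^d$ and in every regular volume. Here $f$ is any function of the spins in a finite set $A$, and $t\ge0$.
\begin{description}
\item[(i)] $\Lip(\hP^tf)\le B_0e^{-b_0t}\,\Lip(f)$.
\item[(ii)] There is a unique invariant probability measure $\pi$, and
\[
\|\hP^tf-\pi(f)\|\le B_0|A|\,e^{-b_0t}\,\Lip(f).
\]
\end{description}
On $\Z^d$, the measure $\pi$ is the weak limit of the finite-volume invariant measures $\pi_V$.
\end{theorem}

The theorem rests on the next estimate, which is proved in Section~\ref{s:shrink}.

\begin{proposition}\label{t:forget}
{\em (Loss of Memory)} There is $\epsilon=\epsilon(T)$, tending to zero exponentially fast as $T\to\infty$, such that for all large $T$, all $X\subset Z\subset{\cal I}$, and all $Y\subset{\cal I}$ with $X\cap Y^{+2}=\emptyset$,
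\[
\|D_X\hP_{Z,Y}\|\le\epsilon^{|X|}\,e^{(m-1)a|Y|}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:stab}]
We work first in a finite volume. Put $\theta=\|W\|/c_0$, and assume $\theta\le1/2$. Then
\[
\hA=(1-\theta)\Big(\A_V+\sum_vW'_v\Big),\qquad W'_v=\frac{W_v+\theta(G_v-I)}{1-\theta}.
\]
Each $W_v'$ has nonnegative off-diagonal entries, and $\|W'\|\le2(1+2/c_0)\|W\|$. After a time change by a factor in $[1/2,1]$, we may therefore assume that the $M_v$ are Markov kernels, so that $m=1$.

Disagreements between two copies driven by the same randomness spread along chains. By Lemma~\ref{t:chain},
\begin{equation}\label{e:speed}
\osc_v(\hP^tf)\le\sum_wq_t(v,w)\,\osc_w(f),
\end{equation}
where $q_t\le1$, and $q_t(v,w)\le B_1e^{-|v-w|/r_1}$ when $|v-w|\ge c_1t+2r$, for a constant $B_1$.

Take $\tau=T$, $v\in V_i$ and $Y={\cal I}\setminus\{i\}^{+2}$. The processes defining $\hP^T$ and $\hP_{{\cal I},Y}$ agree unless an $M$-clock rings in a block of $\{i\}^{+2}$. Hence $\|\hP^T-\hP_{{\cal I},Y}\|\le2\cdot5^da$, and Proposition~\ref{t:forget} gives
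\[
\|D_i\hP^T\|\le\epsilon+4\cdot5^da .
\]
Let $\bar f$ be obtained from $f$ by resetting all spins in $Q_i\cap V$. Then $\|f-\bar f\|\le(3\ell)^d\Lip(f)$ and $\Lip(\bar f)\le\Lip(f)$, and $\bar f$ does not depend on the spins in $Q_i$. Apply $\osc_v(g)\le2\|D_ig\|$ to $g=\hP^T(f-\bar f)$, and apply (\ref{e:speed}) to $\bar f$. We get
\[
\osc_v(\hP^Tf)\le\Big[2(3\ell)^d(\epsilon+4\cdot5^da)+B_1\sum_{|u|>\ell}e^{-|u|/r_1}\Big]\Lip(f).
\]
Since $\ell$ is of order $T$ and $\epsilon$ is exponentially small, we can choose first $T$ and then $\eta$ so that the bracket is at most $1/2$. For $t\le T$, (\ref{e:speed}) gives $\Lip(\hP^tf)\le{\rm const}\cdot\Lip(f)$. Iteration proves (i).

For (ii), bound the total oscillation of $\hP^tf$ by $\sum_v\osc_v(\hP^tf)$. Use (i) for the at most $|A|(2c_1t+4r+1)^d$ sites within distance $c_1t+2r$ of $A$, and use (\ref{e:speed}) for the others. After adjusting $B_0$ and $b_0$, the total oscillation is at most $B_0|A|e^{-b_0t}\Lip(f)$.

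This bound and (i) are uniform in $V$, so they pass to $\Z^d$. An invariant measure $\pi$ exists by compactness, and $\pi(f)=\pi(\hP^tf)$ gives (ii) and uniqueness. Finally, letting $V\uparrow\Z^d$ and then $t\to\infty$ in (ii) shows that $\pi_V(f)\to\pi(f)$.
\end{proof}

\subsection{Dynamics in a Shrinking Volume}\label{s:shrink}

\begin{lemma}\label{t:shrink}
Let $(U_t)_{0\le t\le\tau}$ be a nonrandom, nonincreasing, piecewise constant family of regular subsets of $V$, possibly empty. Let $P^U$ be the transition kernel over $[0,\tau]$ of the process whose generator at time $t$ is $\A_{U_t}$. Then, for a constant $c_2$,
\[
\|P^U-P^U\mu_{U_\tau}\|\le\big(2c_2|U_0|e^{-\kappa\tau}\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
For a probability measure $\rho$ on $\Sigma^V$, put $H_U(\rho)=H(\rho\,|\,\rho\mu_U)$. This is the average, over the spins off $U$, of the relative entropy of the conditional law on $U$ with respect to $\mu_U$.

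Let $\mu$ be the Gibbs measure in $V$. By the chain rule, $H_U(\rho)$ equals $H(\rho|\mu)$ minus the relative entropy of the marginals of $\rho$ and $\mu$ on $V\setminus U$. It follows that $H_{U'}(\rho)\le H_U(\rho)$ when $U'\subset U$.

Let $\rho_t$ be the law at time $t$, starting from $x$. While $U_t=U$ is constant, the spins off $U$ are frozen. Applying (UE) conditionally on them shows that $e^{\kappa t}H_U(\rho_t)$ does not increase. At the times when $U_t$ shrinks, $H_{U_t}(\rho_t)$ does not increase either. Initially it equals $-\log\mu_{U_0}(x,x)\le c_2|U_0|$, because the potential is bounded. So $H_{U_\tau}(\rho_\tau)\le c_2|U_0|e^{-\kappa\tau}$, and Pinsker's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{t:forget}]
Choose $X'\subset X$ in a single residue class modulo $4$, with $|X'|\ge4^{-d}|X|$. The boxes $Q_i$, $i\in X'$, are at distance more than $\ell>2r$ from each other and from $V_Y$. We will show that
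\begin{equation}\label{e:sparse}
\|D_{X'}\hP_{Z,Y}\|\le\epsilon_1^{|X'|}e^{(m-1)a|Y|},\qquad
\epsilon_1:=4p+2\big(2c_2(3\ell)^de^{-\kappa T}\big)^{1/2}.
\end{equation}
For large $T$ we have $\epsilon_1\le1$, and the proposition follows with $\epsilon=2\epsilon_1^{1/4^d}$.

\medskip\noindent{\em Step 1: Early and late rings.}
Take two independent families of rate-one clocks on $V_Z$, called first and second. For $i\in X'$ we define shrinking regular sets $U^i_t$, starting from $U^i_0=Q_i\cap V_Z$. Write $U_t=\bigcup_iU^i_t$.

A ring of a first clock at $(v,t)$ with $v\notin U_{t-}$ is called {\em late}. It removes from $U_{t-}$ every elementary cube that contains a site within distance $r$ of $v$. A ring of a second clock at $(v,t)$ with $v\in U_{t-}$ is called {\em early}. All other rings of the two families are discarded.

The choice between the two families is predictable. Hence the early and late rings together form independent rate-one Poisson processes on $V_Z$, and we use them as the $G$-clocks. All $M$-rings are declared late; they remove nothing. The path $U^i$ is determined by the first clocks within distance $r$ of $Q_i$. So the paths $U^i$ are independent of each other, of the second clocks, and of the $M$-clocks.

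\medskip\noindent{\em Step 2: Reordering.}
If a late $G$-ring at $w$ precedes an early ring at $v$, then $|v-w|>r$, since otherwise $v$ would have been removed. Thus $G_v$ and $G_w$ commute. Early rings also commute with all $M$-rings, and with early rings in other boxes.

We may therefore move all early rings to the left and group them by box. Averaging over the second clocks gives
\[
\hP_{Z,Y}=\E\Big[\Big(\prod_{i\in X'}P^{U^i}\Big)L\Big],
\]
where $L$ is the ordered product over the late rings. If $\nu$ is the number of $M$-rings, then $\|L\|\le m^\nu$ and $\E[m^\nu]\le e^{(m-1)a|Y|}$. Since $D_i$ commutes with $P^{U^j}$ for $j\ne i$, independence yields
\[
\|D_{X'}\hP_{Z,Y}\|\le e^{(m-1)a|Y|}\prod_{i\in X'}\E\|D_iP^{U^i}\| .
\]

\medskip\noindent{\em Step 3: One box.}
Suppose that a site of $Q_i'\cap V_Z$ has been removed by time $\tau$. The ring that removed it lies either outside $Q_i$ or in an elementary cube that was removed earlier. Tracing back gives a chain of first-clock rings from outside $Q_i$ to within distance $\ell/2+r_1$ of $K_i$. All of its rings but the first lie in $Q_i$. Since $\ell/2-2r_1\ge\ell/4$, the index $i$ is fast for the first clocks. So, except on an event of probability at most $p$,
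\begin{equation}\label{e:good}
U^i_\tau\supset Q_i'\cap V_Z .
\end{equation}

Fix a path $U=U^i$ satisfying (\ref{e:good}), and let $x,x'$ agree off $V_i$. Run the process with kernel $P^U$ from $x$ and from $x'$, using the same randomness. The two copies can differ only in $V_Z$. By (C), they differ only in $Q_i'$, except with probability at most $p$. Hence they agree off $U_\tau$ with probability at least $1-p$.

The measure $\mu_{U_\tau}(y,\cdot)$ depends only on the spins of $y$ off $U_\tau$. Therefore $\|D_iP^U\mu_{U_\tau}\|\le2p$, and Lemma~\ref{t:shrink} gives
\[
\|D_iP^U\|\le2p+2\big(2c_2(3\ell)^de^{-\kappa T}\big)^{1/2}.
\]
When (\ref{e:good}) fails, we use $\|D_iP^U\|\le2$. Thus $\E\|D_iP^{U^i}\|\le\epsilon_1$, which proves (\ref{e:sparse}).
\end{proof}

\section{Uniform Spectral Gap and Multiplicative Ergodicity}\label{s:spec}

In this section $W$ is an arbitrary complex perturbation and $m=2$. The constants $T$, $\eta$ and $b_0$ are chosen anew.

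\begin{theorem}\label{t:mmet}
{\em (Multiplicative Mean Ergodic Theorem)} There are $\eta,b_0>0$ and $T<\infty$ such that the following hold for every regular $V$, every boundary condition, and every perturbation with $\|W\|\le\eta$.
\begin{description}
\item[(i)] $\hA$ has an algebraically simple eigenvalue $\Lambda$, and all its other eigenvalues have real part at most ${\rm Re}\,\Lambda-b_0$.
\item[(ii)] The multiplicative Poisson equation (\ref{e:mpe}) has a solution $\cf=e^{\cF}$ with $\cF=\sum_{A\subset V}\cF_A$. Here $\cF_A$ depends only on the spins in $A$, $|\cF_\emptyset|\le|V|$, and
\begin{equation}\label{e:pot}
\sup_v\sum_{A\ni v}e^{b_0(|A|+\diam A)}\|\cF_A\|\le\|W\|/\eta .
\end{equation}
\item[(iii)] For $t\ge T$,
\[
\hP^t\one=\exp(t\Lambda+\cF+{\cal R}_t),\qquad\|{\cal R}_t\|\le2|V|e^{-b_0t}.
\]
\end{description}
Moreover, $\Lambda$ and the $\cF_A$ are analytic in $W$, and they are real when $W$ is real.
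\end{theorem}

We deduce this from an expansion in space-time. A {\em cell} is a pair $(i,k)\in{\cal I}\times\{0,\dots,n\}$, and $k$ is its {\em level}. Levels count applications of $\hP^\tau$, so level $0$ carries the test function and level $n$ carries the initial state. Two distinct cells $(i,k)$ and $(j,k')$ are {\em adjacent} if $|i-j|\le6$ and $|k-k'|\le1$. Degrees in this graph are at most $\Delta=3\cdot13^d$.

Put $\zeta=(2e^2\Delta)^{-1}$. A given cell lies in at most $(e\Delta)^k$ connected sets of size $k$. Hence, summing over the connected sets $\Gamma$ that contain a given cell $c$,
\begin{equation}\label{e:sum}
\sum_{\Gamma\ni c}e^{|\Gamma|}\zeta^{|\Gamma|}\le1 .
\end{equation}

\begin{proposition}\label{t:exp}
{\em (Excursion Expansion)} One can choose $\delta$, $T$ and $\eta$ so that the following holds. Let $\|W\|\le\eta$, $\tau\in[T,2T]$ and $n\ge1$. Let $g=\prod_{i\in{\cal I}}(1+\phi_i)$, where $\phi_i$ is a function of the spins in $V_i$ with $\|\phi_i\|\le\delta$. Then
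\[
\hP^{n\tau}g\,(x)=\exp\sum_\Gamma\Psi(\Gamma),\qquad|\Psi(\Gamma)|\le\zeta^{|\Gamma|},
\]
where $\Gamma$ ranges over the nonempty connected sets of cells. Furthermore:
\begin{description}
\item[(a)] $\Psi(\Gamma)$ depends on $x$ only through the blocks $i$ with $(i,n)\in\Gamma$. It depends on $g$ only through the $\phi_i$ with $(i,0)\in\Gamma$, and it vanishes if one of these is zero.
\item[(b)] If $\Gamma$ misses level $n$, then $\Psi(\Gamma)$ is unchanged when $n$ is increased. If $\Gamma$ misses level $0$, then it is unchanged when both $\Gamma$ and $n$ are raised by one level.
\item[(c)] $\Psi(\Gamma)$ is analytic in $W$, and real for real $W$ and $g$. If $\Gamma$ misses level $0$, it vanishes at $W=0$.
\item[(d)] Suppose $K_j\subset V$ for every $j$ within distance $3$ of the projection of $\Gamma$ to $\Z^d$. Then $\Psi(\Gamma)$ involves only the kernels $G_v,W_v$ with $v$ in these cubes, and it is otherwise independent of $V$ and of the boundary condition.
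\end{description}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:mmet}]
A {\em shape} $[\Gamma]$ is a connected set of cells, considered up to a shift of levels. Let $h\le|\Gamma|$ be the number of levels it occupies. By (a) and (b), each shape has two values. The first, $\Psi^\circ[\Gamma]$, is taken when it misses both level $0$ and level $n$. The second, $\Psi^\partial[\Gamma](x)$, is taken when it meets level $n$ and misses level $0$.

For $g=\one$ the sets meeting level $0$ do not contribute. So the exponent in Proposition~\ref{t:exp} equals
\[
\sum_{[\Gamma]}(n-h)_+\Psi^\circ[\Gamma]+\sum_{[\Gamma]:\,h\le n}\Psi^\partial[\Gamma](x)
=n\tau\Lambda_\tau+\cF_\tau(x)+{\cal R}(x),
\]
where
\begin{equation}\label{e:LF}
\tau\Lambda_\tau=\sum_{[\Gamma]}\Psi^\circ[\Gamma],\qquad
\cF_\tau=\sum_{[\Gamma]}\Psi^\partial[\Gamma]-\sum_{[\Gamma]}h\,\Psi^\circ[\Gamma].
\end{equation}
Only shapes with $h>n$ contribute to ${\cal R}$. By (\ref{e:sum}) we have $\sum_{[\Gamma]}e^{|\Gamma|}\zeta^{|\Gamma|}\le|V|$, and therefore $\|{\cal R}\|\le2|V|e^{-n}$.

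For general $g$ as in the proposition, the additional terms come from the sets that meet level $0$. Those that miss level $n$ do not depend on $x$ or $n$. Hence
\begin{equation}\label{e:theta}
\hP^{n\tau}g=\hP^{n\tau}\one\cdot\exp\big\{\Theta(g)+O(|V|e^{-n})\big\},
\end{equation}
where $\Theta(g)$ is the sum of these terms over all connected sets in ${\cal I}\times\{0,1,2,\dots\}$ that meet level $0$.

The functions $g$ of this form span all functions on $\Sigma^V$. It follows that
\[
e^{-n\tau\Lambda_\tau}\hP^{n\tau}=\widehat Q+O(e^{-n}),
\]
with a constant that may depend on $V$, where $\widehat Q$ has rank one and $\widehat Q\one=e^{\cF_\tau}$. Thus $e^{\tau\Lambda_\tau}$ is an algebraically simple eigenvalue of $\hP^\tau$, and all other eigenvalues are smaller in modulus by a factor of at least $e$.

By the spectral mapping theorem, $\hA$ has a simple eigenvalue $\Lambda$ with $e^{\tau\Lambda}=e^{\tau\Lambda_\tau}$. Its other eigenvalues have real part at most ${\rm Re}\,\Lambda-1/\tau$, and $\widehat Q$ is the spectral projection for $\Lambda$. Along the segment from $0$ to $W$, both $\Lambda$ and $\Lambda_\tau$ are continuous and start at $0$, so they are equal. In particular, neither $\Lambda_\tau$ nor $e^{\cF_\tau}=\widehat Q\one$ depends on $\tau$.

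Set $\cF=\cF_T$ and $b_0=\min\{1/(2T),\,1/(\ell^d+6\ell)\}$. Then (i) holds. Taking $n=\lfloor t/T\rfloor$ and $\tau=t/n$ gives (iii).

For (ii), let $\cF_\emptyset$ be the constant term in (\ref{e:LF}). Let $\cF_A$ collect the terms $\Psi^\partial[\Gamma]$ for which $A$ is the union of the blocks in the highest level of $\Gamma$. For these, $|A|+\diam A\le(\ell^d+6\ell)|\Gamma|$. By (c) and the Schwarz lemma, applied to $z\mapsto z\eta W/\|W\|$, we have $\|\Psi^\partial[\Gamma]\|\le\zeta^{|\Gamma|}\|W\|/\eta$. Now (\ref{e:pot}) follows from (\ref{e:sum}). The last assertion follows from (c) and uniform convergence.
\end{proof}

\subsection{A Drift Inequality}

Let $X^-\subset{\cal I}$; we think of it as the set of blocks on which a function depends. Given $Y\subset{\cal I}$, put $N=(X^-\cup Y)^{+2}$. For $E\subset{\cal I}\setminus N$ define
\[
L(X^-,Y,E)=\sum_{Y'\subset Y}\sum_{E'\subset E}(-1)^{|Y\setminus Y'|+|E\setminus E'|}\,\hP_{N\cup E',Y'} .
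\]
Apply M\"obius inversion, first in $E$ and then in $Y$, and use $\sum_X\Pi_X=I$. For every $X^-$ this gives
\begin{equation}\label{e:mob}
\hP^\tau=\sum_Y\ \sum_{E\subset{\cal I}\setminus N}\ \sum_X\ \Pi_XL(X^-,Y,E).
\end{equation}
The next bound plays the part of the drift condition in \cite{KM}: whatever $X^-$ is, one step returns it to the empty set, up to terms that are exponentially small in their size.

\begin{lemma}\label{t:drift}
For every $\delta>0$ one can choose $T$, and then $\eta$, so that for all $\|W\|\le\eta$, all $\tau\in[T,2T]$, and all $f$ depending only on the spins in $V_{X^-}$,
\[
\|\Pi_XL(X^-,Y,E)f\|\le\delta^{|X\cup Y\cup E|}\|f\| .
\]
\end{lemma}

\begin{proof}
Assume $\|f\|\le1$ and $a\le1/2$, and put $\sigma=|X\cup Y\cup E|$. The value at $x$ of the function to be bounded is the alternating sum, over $X'\subset X$, $Y'\subset Y$ and $E'\subset E$, of the terms $\hP_{N\cup E',Y'}f(x^{X'})$. Here $x^{X'}$ equals $x$ on $V_{X'}$ and the reference spin elsewhere.

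Realize all these terms with the same clocks and uniform variables. Each is then the expectation of a random variable bounded by $2^\nu$, where $\nu$ is the number of $M$-rings in $V_Y$. Put
\[
\beta=2^{|X|+|Y|+|E|}e^{a|Y|}\le16^\sigma .
\]
We give three bounds on the alternating sum.

\smallskip\noindent{\em Perturbed blocks.}
If some block of $Y$ contains no $M$-ring, the sum cancels pathwise. A Poisson variable $\xi$ of mean at most $a$ satisfies $\E[2^\xi;\xi\ge1]\le2ae^a$. This gives the bound $\beta(2a)^{|Y|}$.

\smallskip\noindent{\em Distant blocks.}
Let $i\in X_{\rm far}:=E\cup(X\setminus N)$. Neither $f$ nor any $M$-ring in $V_Y$ reads a spin in $Q_i$. Suppose that $i$ is not fast. By (C), the random variable is then unaffected by whether $i\in E'$, and by whether $i\in X'$. So the sum cancels pathwise unless every $i\in X_{\rm far}$ is fast.

These events are independent for $i$ in one residue class modulo $3$, and they are independent of $\nu$. For $p\le1$ this gives the bound $\beta p^{|X_{\rm far}|/3^d}$.

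\smallskip\noindent{\em Nearby blocks.}
Let $X_{\rm near}=(X\cap N)\setminus Y^{+2}$. Apply Proposition~\ref{t:forget} to each $D_{X_{\rm near}}\hP_{N\cup E',Y'}$, and bound the other factors of $\Pi_X$ by their norms. This gives the bound $\beta\epsilon^{|X_{\rm near}|}$.

\smallskip
The sets $Y^{+2}$, $X_{\rm far}$ and $X_{\rm near}$ cover $X\cup Y\cup E$, so one of them has at least $\sigma/3$ elements. Also $|Y^{+2}|\le5^d|Y|$. With $\theta=\max\{2a,p,\epsilon\}\le1$, the best of the three bounds is therefore at most
\[
\big(16\,\theta^{1/(3\cdot5^d)}\big)^\sigma .
\]
Choose $T$ to make $p$ and $\epsilon$ small, and then $\eta$ to make $a$ small.
\end{proof}

\subsection{Summation over Excursions}

We use the following form of the theorem of Koteck\'y and Preiss \cite{KP}. In a finite graph, a {\em polymer} is a nonempty connected set of vertices. Two polymers are {\em compatible} if they are disjoint and no edge joins them.

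\begin{lemma}\label{t:kp}
There is $\delta_0=\delta_0(\Delta)>0$ with the following property. In a finite graph with degrees at most $\Delta$, let the polymers have complex weights with $|w(\gamma)|\le\delta_0^{|\gamma|}$. Then
\[
\sum_{\{\gamma_1,\dots,\gamma_k\}\ {\rm compatible}}\ \prod_jw(\gamma_j)=\exp\sum_\Gamma\Psi(\Gamma),
\qquad|\Psi(\Gamma)|\le\zeta^{|\Gamma|},
\]
where the empty family is included and $\Gamma$ ranges over the polymers. The term $\Psi(\Gamma)$ is determined by the graph induced on $\Gamma$ and by the weights of the polymers in $\Gamma$. It is analytic in these weights and real when they are real. It vanishes unless the polymers in $\Gamma$ with nonzero weight cover $\Gamma$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{t:exp}]
Take $\delta=\delta_0/7$, and choose $T$ and $\eta$ by Lemma~\ref{t:drift}. A {\em history} consists of a set $X_0$ and of triples $(Y_k,E_k,X_k)$, $1\le k\le n$, with $E_k\cap(X_{k-1}\cup Y_k)^{+2}=\emptyset$. Define
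\[
f_0=\prod_{i\in X_0}\phi_i,\qquad f_k=\Pi_{X_k}L(X_{k-1},Y_k,E_k)f_{k-1}.
\]
The {\em weight} of the history is $f_n(x)$. Its {\em support} consists of the cells $(i,0)$ with $i\in X_0$, and the cells $(i,k)$ with $i\in X_k\cup Y_k\cup E_k$.

By (\ref{e:mob}), $\hP^{n\tau}g(x)$ is the sum of the weights of all histories. The empty history has weight $1$. Since $f_k$ depends only on the spins in $V_{X_k}$, Lemma~\ref{t:drift} shows that a history with support $\gamma$ has weight at most $\delta^{|\gamma|}$ in modulus.

We claim that weights factorize. Split the support into two parts with no adjacent cells between them, and mark the corresponding sets by $'$ and $''$. For each $k\ge1$, the sets
\[
O_k'=(X'_{k-1}\cup Y_k'\cup E'_k\cup X'_k)^{+3},\qquad
O_k''=(X''_{k-1}\cup Y_k''\cup E''_k\cup X''_k)^{+3}
\]
are disjoint. In particular, the constraint on $E_k$ holds if and only if it holds for each part.

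Each generator occurring in $L(X_{k-1},Y_k,E_k)$ is a sum of two terms, which read and change only spins in $V_{O_k'}$ and in $V_{O_k''}$, respectively. The alternating sums factorize accordingly. So does $\Pi_{X_k}$, which is a product over blocks. Thus $f_{k-1}=f'_{k-1}f''_{k-1}$ implies $f_k=f'_kf''_k$, and the claim follows by induction.

For connected $\gamma$, let $w(\gamma)$ be the total weight of the histories with support $\gamma$. A cell can belong to a nonempty selection of $X_k,Y_k,E_k$ in at most $7$ ways. Hence $|w(\gamma)|\le\delta_0^{|\gamma|}$. By factorization, $\hP^{n\tau}g(x)$ is the sum on the left in Lemma~\ref{t:kp}, and the expansion follows.

It suffices to check (a)--(d) for the weights $w(\gamma)$. Parts (a) and (d), as well as analyticity and reality, are immediate from their definition. For (b), note that $f_k$ is constant when $X_k=\emptyset$, and that an empty level leaves a constant function unchanged.

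Finally, let $W=0$, and take a nonempty history with $X_0=\emptyset$. At its first nonempty level $k$ we have $f_{k-1}=\one$. All the kernels $\hP_{Z,Y'}$ fix $\one$, so $f_k=0$. This completes (c).
\end{proof}

\section{Steady States and Large Deviations}\label{s:cons}

In this section $W$ is a perturbation on $\Z^d$.

\begin{theorem}\label{t:gibbs}
{\em (Gibbs Property)} There are $\eta_1,b_1>0$ such that, for every Markovian $W$ with $\|W\|\le\eta_1$, the invariant measure $\pi$ is a Gibbs measure for a real potential $J+J'$ with
\[
\sup_v\sum_{A\ni v}e^{b_1(|A|+\diam A)}\|J'_A\|\le\|W\|/\eta_1 .
\]
\end{theorem}

\begin{proof}
Let $\mu$ be the Gibbs measure for $J$ in a regular volume $V$. By reversibility, the adjoint of $\hA$ in $L_2(\mu)$ is
\[
\hA^*=\A_V+\sum_vW_v^*,\qquad W^*_v(x,y)=W_v(y,x)\,\mu(y)/\mu(x).
\]
The kernel $W_v^*$ is local with range $2r$, and $\|W^*\|\le{\rm const}\cdot\|W\|$. Away from the boundary it does not depend on $V$. For small $\|W\|$, Theorem~\ref{t:mmet} therefore applies to $\hA^*$, with $2r$ in place of $r$.

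The principal eigenvalue of $\hA^*$ is $0$, since $\hA$ is a Markov generator. The density $\pi_V/\mu$ solves the corresponding equation (\ref{e:mpe}). By simplicity, $\pi_V$ is proportional to $e^{\cF}\mu$.

Let $J'_A$, $A\neq\emptyset$, be minus the sum that defines $\cF_A$, now taken over shapes in all of $\Z^d$. Its terms are well defined by Proposition~\ref{t:exp}~(d). The bound on $J'$ is proved as in (\ref{e:pot}).

Fix a finite set $U$. By (d) and (\ref{e:sum}), the sum $\sum_{A\cap U\ne\emptyset}\cF_A$ converges uniformly to $-\sum_{A\cap U\ne\emptyset}J'_A$ as $V\uparrow\Z^d$. Hence the conditional law of $\pi_V$ on $U$, given the other spins, converges uniformly to the Gibbs kernel of $J+J'$. This kernel is continuous, and $\pi_V\to\pi$ weakly by Theorem~\ref{t:stab}. So $\pi$ satisfies the DLR equations for $J+J'$.
\end{proof}

From now on, $\eta$ is the constant in Theorem~\ref{t:mmet}, decreased if necessary so that $\eta\le\eta_0$.

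\begin{theorem}\label{t:analytic}
{\em (Analytic Response)} Let $W(z)$ be conservative, with entries analytic in $z$ on an open set ${\cal O}\subset\mathbb C^k$, and suppose $\|W(z)\|\le\eta$ there. For every local function $f$ there is an analytic function on ${\cal O}$ that equals $\pi(f)$ whenever $W(z)$ is Markovian.

In particular, for a Markovian $W$, the response series for the perturbation $zW$ converges for $|z|<\eta/\|W\|$. This radius does not depend on $f$.
\end{theorem}

\begin{proof}
A local function is a finite linear combination of products $g=\prod_i(1+\phi_i)$ with $\|\phi_i\|\le\delta$ and with finitely many nonzero $\phi_i$. It suffices to treat such a $g$.

Since $\hP^t\one=\one$, equation (\ref{e:theta}) gives $\hP^{nT}g\to e^{\Theta(g)}$. So $\pi_V(g)=e^{\Theta(g)}$ in the Markovian case. By Proposition~\ref{t:exp}~(a), every set that contributes to $\Theta(g)$ contains one of finitely many fixed cells. By (c), (d) and (\ref{e:sum}), $\Theta(g)$ is analytic in $z$ and converges uniformly on ${\cal O}$ as $V\uparrow\Z^d$. The limit is analytic, and $\pi_V(g)\to\pi(g)$.
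\end{proof}

Next let $F_v$ be a real function of the spins within distance $r$ of $v$, with $\|F_v\|\le1$. For the perturbed process in $V$, define
\[
S_t=\int_0^t\sum_vF_v(\Phi(s))\,ds,
\]
where the sum is over the sites whose ball of radius $r$ lies in $V$.

\begin{theorem}\label{t:ldp}
{\em (Space-Time Averages)} Let $W$ be Markovian with $\|W\|\le\eta/2$.
\begin{description}
\item[(i)] For all complex $|\alpha|\le\eta/2$, all regular $V$, all $x$ and all $t\ge T$, we have $\E_x[e^{\alpha S_t}]\ne0$.
\item[(ii)] Suppose that $G$, $W$ and $F$ are translation invariant. Then there is a function $\lambda$, analytic in $|\alpha|<\eta/2$, such that for real $\alpha$ in this disc
\[
\frac1{t|V|}\log\E_x[e^{\alpha S_t}]\to\lambda(\alpha).
\]
Here $t$ and the side of the regular cube $V$ tend to infinity in any manner, and the convergence is uniform in $x$ and in the boundary condition.
\end{description}
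\end{theorem}

\begin{proof}
By the Feynman--Kac formula, $\E_x[e^{\alpha S_t}]=\hP^t\one(x)$ for the perturbation $(W_v+\alpha F_v)$. Theorem~\ref{t:mmet} gives (i). It also shows that the expression in (ii) equals $\Lambda/|V|+O(1/t)$.

In (\ref{e:LF}), divide each term $\Psi^\circ[\Gamma]$ equally among the cells of $\Gamma$. This gives $T\Lambda=\sum_{i\in{\cal I}}\lambda_i(\alpha)$, where $\lambda_i$ is analytic and $|\lambda_i|\le1$ by (\ref{e:sum}). By Proposition~\ref{t:exp}~(d) and translation invariance, $\lambda_i$ converges uniformly to one analytic function $\lambda_\infty$ as the distance from $K_i$ to $\Z^d\setminus V$ grows. Hence (ii) holds with $\lambda=\lambda_\infty/(T\ell^d)$.
\end{proof}

Thus there is no dynamical phase transition at $\alpha=0$. This contrasts with kinetically constrained models, where such a transition does occur for the activity \cite{Gar}.

\section{Examples}\label{s:ex}

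\subsection{Planar Models}

For translation-invariant finite-range potentials on $\Z^2$, weak spatial mixing implies strong mixing for squares \cite{MOS}. All of our results therefore hold under weak mixing alone in two dimensions.

\subparagraph{The driven Potts model.}
Let $\Sigma=\Z/q\Z$, and let $J_{\{v,w\}}=-\beta\,\one\{x_v=x_w\}$ for nearest neighbors. Weak mixing holds for every $0\le\beta<\beta_c=\log(1+\sqrt q)$, by \cite{Alex} and \cite{BD}. Add to the heat-bath dynamics the perturbation
\[
W_vf(x)=z\,[f(x^{v+})-f(x)],\qquad z>0,
\]
where $x^{v+}$ is $x$ with the spin at $v$ increased by $1$ modulo $q$. For $q\ge3$ this drives each spin around a cycle, and detailed balance fails.

For every $\beta<\beta_c$ and all small $z$, the process has a unique invariant measure and converges to it exponentially fast. This measure is Gibbs, and its local expectations are analytic in $z$. The same conclusions hold if the perturbation is a biased exchange of neighboring spins, or a weak coupling to a second heat bath at any temperature.

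\subsection{Other Dimensions}

On $\Z$, every translation-invariant finite-range potential is strongly mixing, by the Perron--Frobenius theorem for its transfer matrix. So the results hold at every temperature, including for frustrated interactions.

For the nearest-neighbor Ising ferromagnet on $\Z^d$, $d\ge3$, strong mixing holds for all $\beta<\beta_c$ \cite{DSS}. Here stability of ergodicity is due to \cite{CD}. Theorems~\ref{t:gibbs}--\ref{t:ldp} add the Gibbs property, the convergence of the response series, and the analyticity of $\lambda$.

\section*{Appendix}

\subsection*{Proof of Lemma~\ref{t:chain}}
The total rate of the clocks at a site is at most $2$. Put $n_1=(2r_1+1)^d$. The expected number of chains of $k$ rings in $[0,t]$ that start at a given site is at most
\[
(2n_1t)^k/k!\le(2en_1t/k)^k .
\]
A chain that travels a distance $D>0$ begins with such a chain for $k=\lceil D/r_1\rceil$. Take $c_1=2e^2n_1r_1$. If $D\ge c_1t$, the bound is at most $e^{-k}\le e^{-D/r_1}$.\hfill$\Box$

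\subsection*{Proof of Lemma~\ref{t:kp}}
The theorem of \cite{KP} states the following. Let $u,u'$ be nonnegative functions on polymers, and suppose that for every $\gamma$,
\[
\sum_{\gamma'\ {\rm incompatible\ with}\ \gamma}|w(\gamma')|\,e^{u(\gamma')+u'(\gamma')}\le u(\gamma).
\]
Then the partition function $\Xi({\cal C})$ of every family ${\cal C}$ of polymers is nonzero. Using the branch of the logarithm obtained by continuation from zero weights, put
\[
\Phi^T({\cal C})=\sum_{{\cal C}'\subset{\cal C}}(-1)^{|{\cal C}\setminus{\cal C}'|}\log\Xi({\cal C}').
\]
The logarithm of the full partition function is $\sum_{\cal C}\Phi^T({\cal C})$. The term $\Phi^T({\cal C})$ vanishes unless ${\cal C}$ is connected under incompatibility. Moreover, for every $\gamma$,
\[
\sum_{{\cal C}\ {\rm incompatible\ with}\ \gamma}|\Phi^T({\cal C})|\exp\sum_{\gamma'\in{\cal C}}u'(\gamma')\le u(\gamma).
\]

Take $u(\gamma)=|\gamma|$ and $u'(\gamma)=|\gamma|\log(1/\zeta)$. The hypothesis holds once
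\[
(\Delta+1)\sum_{k\ge1}(e^2\Delta\delta_0/\zeta)^k\le1 .
\]
Let $\Psi(\Gamma)$ be the sum of $\Phi^T({\cal C})$ over the families whose union is $\Gamma$. Applying the conclusion to a single vertex of $\Gamma$ gives $|\Psi(\Gamma)|\le\zeta^{|\Gamma|}$. The other properties follow from the formula for $\Phi^T$, which vanishes if some polymer of ${\cal C}$ has weight zero.\hfill$\Box$

\begin{thebibliography}{99}\small

\bibitem{AALV} D.~Aharonov, I.~Arad, Z.~Landau and U.~Vazirani. The detectability lemma and quantum gap amplification. In {\em Proc.\ 41st ACM STOC}, 2009.

\bibitem{AH} M.~Aizenman and R.~Holley. Rapid convergence to equilibrium of stochastic Ising models in the Dobrushin Shlosman regime. In {\em Percolation Theory and Ergodic Theory of Infinite Particle Systems}. Springer, 1987.

\bibitem{Alex} K.S.~Alexander. On weak mixing in lattice models. {\em Probab.\ Theory Related Fields}, 110, 1998.

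\bibitem{BD} V.~Beffara and H.~Duminil-Copin. The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$. {\em Probab.\ Theory Related Fields}, 153, 2012.

\bibitem{BK} J.~Bricmont and A.~Kupiainen. High temperature expansions and dynamical systems. {\em Comm.\ Math.\ Phys.}, 178, 1996.

\bibitem{CD} N.~Crawford and W.~De Roeck. Stability of the uniqueness regime for ferromagnetic Glauber dynamics under non-reversible perturbations. {\em Ann.\ Henri Poincar\'e}, 19, 2018.

\bibitem{CLMP} T.S.~Cubitt, A.~Lucia, S.~Michalakis and D.~P\'erez-Garc\'{\i}a. Stability of local quantum dissipative systems. {\em Comm.\ Math.\ Phys.}, 337, 2015.

\bibitem{DS} W.~De Roeck and M.~Sch\"utz. An exponentially local spectral flow for possibly non-self-adjoint perturbations of non-interacting quantum spins, inspired by KAM theory. {\em Lett.\ Math.\ Phys.}, 107, 2017.

\bibitem{DSS} J.~Ding, J.~Song and R.~Sun. A new correlation inequality for Ising models with external fields. {\em Probab.\ Theory Related Fields}, 186, 2023.

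\bibitem{DSVW} M.~Dyer, A.~Sinclair, E.~Vigoda and D.~Weitz. Mixing in time and space for lattice spin systems: A combinatorial view. {\em Random Structures Algorithms}, 24, 2004.

\bibitem{Gar} J.P.~Garrahan, R.L.~Jack, V.~Lecomte, E.~Pitard, K.~van Duijvendijk and F.~van Wijland. Dynamical first-order phase transition in kinetically constrained models of glasses. {\em Phys.\ Rev.\ Lett.}, 98, 2007.

\bibitem{KM} I.~Kontoyiannis and S.P.~Meyn. Spectral theory and limit theorems for geometrically ergodic Markov processes. {\em Ann.\ Appl.\ Probab.}, 13, 2003.

\bibitem{KP} R.~Koteck\'y and D.~Preiss. Cluster expansion for abstract polymer models. {\em Comm.\ Math.\ Phys.}, 103, 1986.

\bibitem{LMS} J.L.~Lebowitz, C.~Maes and E.R.~Speer. Statistical mechanics of probabilistic cellular automata. {\em J.\ Stat.\ Phys.}, 59, 1990.

\bibitem{Lig} T.M.~Liggett. {\em Interacting Particle Systems}. Springer, 1985.

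\bibitem{MN} C.~Maes and K.~Neto\v cn\'y. Spacetime expansions for weakly coupled interacting particle systems. {\em J.\ Phys.\ A}, 35, 2002.

\bibitem{MS} C.~Maes and S.B.~Shlosman. When is an interacting particle system ergodic? {\em Comm.\ Math.\ Phys.}, 151, 1993.

\bibitem{Mar} F.~Martinelli. Lectures on Glauber dynamics for discrete spin models. In {\em Lecture Notes in Math.}, 1717. Springer, 1999.

\bibitem{MO} F.~Martinelli and E.~Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region. II. The general case. {\em Comm.\ Math.\ Phys.}, 161, 1994.

\bibitem{MOS} F.~Martinelli, E.~Olivieri and R.H.~Schonmann. For 2-D lattice spin systems weak mixing implies strong mixing. {\em Comm.\ Math.\ Phys.}, 165, 1994.

\bibitem{SS} S.~Shao and K.~Shi. Coupling independence implies zero-freeness. arXiv:2610.12456, 2026.

\bibitem{SZ} D.W.~Stroock and B.~Zegarlinski. The logarithmic Sobolev inequality for discrete spin systems on a lattice. {\em Comm.\ Math.\ Phys.}, 149, 1992.

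\bibitem{Yar} D.A.~Yarotsky. Ground states in relatively bounded quantum perturbations of classical lattice systems. {\em Comm.\ Math.\ Phys.}, 261, 2006.

\end{thebibliography}

\end{document}
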